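\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\GG{\mathbb{G}}
\newcommand\HH{\mathbb{H}}
\newcommand\Af{\mathbb{A}_{\mathrm f}}
\newcommand\Kf{K_{\mathrm f}}
\newcommand\pp{\mathfrak{p}}
\newcommand\calH{\mathcal{H}}
\newcommand\calF{\mathcal{F}}
\newcommand\calE{\mathcal{E}}
\newcommand\calS{\mathcal{S}}
\newcommand\calV{\mathcal{V}}
\newcommand\tX{\widetilde{X}}
\newcommand\Pl{\varrho_{\mathrm{Pl}}}
\newcommand\bs{\backslash}
\newcommand\SO{\mathrm{SO}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\norm[1]{\lVert #1\rVert}
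\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[QUE from any one Hecke operator]{Quantum unique ergodicity for
hyperbolic $4$-manifolds from any one Hecke operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity, up to escape of mass, for joint
quasimodes of the Laplacian and of one arbitrary non-scalar Hecke operator on
a congruence hyperbolic $4$-manifold. More generally, for any sequence of
Laplace quasimodes, the mass of the non-uniform part of the quantum limit is at
most the mass of the absolutely continuous part of the limiting Hecke spectral
measure. Every absolutely continuous spectral measure does arise from scarred
quasimodes, and the first statement fails in every dimension greater than $4$.
\end{abstract}

\maketitle
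\tableofcontents

\section{Introduction}

\subsection{Background}
The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS}
predicts that the $L^2$-mass of Laplace eigenfunctions on a compact negatively
curved manifold equidistributes as the eigenvalue grows. On a congruence
manifold one may assume in addition that the functions are Hecke
eigenfunctions. Under this assumption Lindenstrauss \cite{Lin} proved the
conjecture for surfaces, combining measure rigidity with the entropy bound of
\cite{BoL}, and Soundararajan \cite{Sound} excluded escape of mass on the
modular surface. Silberman and Venkatesh \cite{SiV} treated certain spaces of
higher rank, and Shem-Tov and Silberman \cite{STS3} treated hyperbolic
$3$-manifolds.

In dimension $4$, Shem-Tov and Silberman \cite{STS4} showed that a limit of
Hecke--Maass forms is a combination of the volume and of the volumes of totally
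geodesic hypersurfaces. For the lattice $\mathrm{SV}_2(\Z)$, de Faveri and
Shem-Tov excluded escape of mass \cite{dFS1}, and then removed the
hypersurfaces for the sequence of Pitale lifts \cite{dFS2}. They also report
ongoing work with Marshall on general Hecke--Maass forms. These results concern
eigenfunctions of the Hecke operators at almost all primes.

A second line of work asks how little arithmetic is needed. Brooks and
Lindenstrauss \cite{BrL} proved QUE on compact congruence surfaces for joint
quasimodes of the Laplacian and of a single operator $T_p$, and Shem-Tov
\cite{ST} used the Hecke algebra of one place in higher rank. In both cases the
hypothesis determines the Satake parameter at one prime. In dimension $4$ the
local Hecke algebra has two generators, so one eigenvalue equation leaves a
whole curve of parameters. If the operator involves several primes, the
equation need not confine the parameter at any one of them to a null set.
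We show that one equation is nevertheless enough, whatever the operator. We
also show that, for a sequence of quasimodes, a restriction on the Hecke
spectrum forces equidistribution exactly when it confines the spectrum to a set
of Plancherel measure zero.

\subsection{Statement of results}
Let $F\subset\R$ be a totally real number field. Let $(V,Q)$ be a
five-dimensional quadratic space over $F$, of signature $(4,1)$ at the given
real place and positive definite at the others. Put $\GG=\SO(V)$ and
$G=\GG(\R)$. For a maximal compact subgroup $K<G$ and an open compact subgroup
$\Kf<\GG(\Af)$ set
$$X=\GG(F)\bs G\times\GG(\Af)/\Kf,\qquad Y=X/K.$$
Then $Y$ is a finite union of congruence quotients of $\HH^4$, and it is compact
unless $F=\Q$. The space studied in \cite{STS4} comes from the form
$2x_0x_1+x_2^2+x_3^2+x_4^2$ over $\Q$.

Call a prime $\pp$ of $F$ \emph{good} if $G_\pp=\GG(F_\pp)$ is split and $\Kf$
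has a hyperspecial subgroup $K_\pp<G_\pp$ as a direct factor. Almost all primes
are good. Fix any finite non-empty set $S$ of good primes, and let $G_S$ and
$K_S$ be the corresponding products. The Hecke algebra
$\calH_S=C_{\mathrm c}(K_S\bs G_S/K_S)$ acts on $L^2(Y)$ and commutes with the
Laplacian $\Delta$.

By a sequence of \emph{quasimodes} we mean, as in \cite{BrL}, unit vectors
$\phi_j\in L^2(Y)$ with
\begin{equation}\label{eq:quasimode}
\norm{(\Delta+r_j^2)\phi_j}=o(r_j),\qquad r_j\to\infty .
\end{equation}
Along a subsequence their microlocal lifts converge to a measure $\mu$ on
$T^1Y$, called a \emph{quantum limit}. It is invariant under the geodesic flow
and projects to the weak-$*$ limit $\bar\mu$ of $\abs{\phi_j}^2\,d\vol$. We
call a measure on $T^1Y$ \emph{uniform} if on each connected component it is a
multiple of the Liouville measure.

\begin{thm}\label{thm:one}
Let $\tau\in\calH_S$ be any element that is not a multiple of the identity. Let
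$\phi_j$ be quasimodes such that $\norm{\tau\phi_j-\lambda_j\phi_j}\to0$ for
some numbers $\lambda_j$. Then every quantum limit of the $\phi_j$ is uniform.
In particular, if $Y$ is compact and connected then $\abs{\phi_j}^2\,d\vol$
converges to the normalized volume.
\end{thm}

Applied to Hecke--Maass forms, this shows that the hypersurfaces in
\cite[Thm.~1]{STS4} never occur. Theorem~\ref{thm:one} follows from a statement
with no arithmetic hypothesis on the $\phi_j$ at all. Let $\Theta_S$ be the
compact space of Satake parameters of unitary spherical representations of
$G_S$, and let $\hat\tau\in C(\Theta_S)$ be the Satake transform of $\tau$. The
Plancherel measure $\Pl$ is carried by the tempered parameters, where it is
equivalent to Lebesgue measure on a torus of dimension $2\abs S$ modulo the
Weyl group. Each $\phi\in L^2(Y)$ has a \emph{Hecke spectral measure}
$\varrho_\phi$ on $\Theta_S$, defined by
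$\langle\tau\phi,\phi\rangle=\int\hat\tau\,d\varrho_\phi$.

\begin{thm}\label{thm:two}
Let $\phi_j$ be any quasimodes with quantum limit $\mu$, and suppose that
$\varrho_{\phi_j}\to\varrho$. Let $\varrho_{\mathrm{ac}}$ be the part of
$\varrho$ that is absolutely continuous with respect to $\Pl$. Then $\mu$ is
the sum of a uniform measure and of a measure of total mass at most
$\varrho_{\mathrm{ac}}(\Theta_S)$. In particular, $\mu$ is uniform whenever
$\varrho\perp\Pl$.
\end{thm}

Neither the singularity condition nor the dimension can be improved.

\begin{thm}\label{thm:sharp}
\begin{enumerate}[(a)]
\item For every probability measure $\varrho\ll\Pl$ there are quasimodes on $Y$
with $\varrho_{\phi_j}\to\varrho$ whose quantum limit is a probability measure
carried by countably many closed geodesics.
\item For every $n\ge5$ there are a congruence hyperbolic $n$-manifold
(possibly disconnected), a non-scalar Hecke operator $\tau$ at a good prime,
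and quasimodes with $\tau\phi_j=0$ whose quantum limit is a probability measure
carried by finitely many closed geodesics.
\end{enumerate}
\end{thm}

\subsection{Discussion}
\subsubsection{Proof ideas}
As in \cite{STS4}, we verify the hypotheses of a measure classification theorem
of Einsiedler and Lindenstrauss. The amplifiers used there, due to Marshall
\cite{Mar}, are adapted to one Satake parameter, and we have none. Instead we
let $j\to\infty$ first. This gives a unitary representation of $G_S$, a
covariant projection-valued measure, and a vector $f$ that records both $\mu$
and $\varrho$. If $\mu$ charges a set on which some geometric object can be
chosen equivariantly, then by Mackey's theorem a piece of $f$ lies in a
representation induced from the stabilizer $H$ of the object. If the
Harish-Chandra function is integrable over $H$, such a representation has
absolutely continuous spectrum. This is the principle of strong temperedness of
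Sakellaridis and Venkatesh \cite[\S6.2]{SaV}. It gives recurrence, and it
disposes of rational geodesics and surfaces. Two cases require more.

A component of zero entropy carries no equivariant object. However, a
Diophantine lemma in the manner of \cite{BoL,SiV} attaches subexponentially many
rational flags to each of its points. A F{\o}lner argument then produces an
equivariant $\pp$-adic flag on an extension, without changing the Hecke spectrum.
The stabilizer of this flag can be too large. We show that in dimension $4$ the
only source of singular spectrum is then a vector fixed by a horospherical
subgroup, and this is incompatible with zero entropy.

The stabilizer $\SO(4)$ of a hypersurface is not tempered, which is the
obstruction met in \cite{STS4}. Here the inducing representation is automorphic,
as in the method of Burger and Sarnak \cite{BS}. The Laplace equation shows that
it has no constant part, and any bound towards the Ramanujan conjecture for
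$\mathrm{GL}_2$ with exponent below $1/4$ then restores integrability.

\subsubsection{Strengthening the result}
When $Y$ has cusps, the limit in Theorem~\ref{thm:one} can be zero. Indeed, on
functions of the adelic height $y$ that are supported high in the cusps, each
Hecke operator acts as a finite combination of dilations. So for
$\chi\in C_{\mathrm c}^\infty(1,2)$ and $r,T\to\infty$, the normalized functions
$y^{3/2+ir}\chi(T^{-1}\log y)$ satisfy the hypothesis for every $\tau$. We do
not know whether one Hecke operator prevents escape of mass for exact
eigenfunctions; the same question for surfaces is raised in \cite{BrL}.
Similarly, Theorem~\ref{thm:sharp} concerns quasimodes, and it says nothing
against QUE for exact eigenfunctions. Our proof gives no rate of convergence.

\subsection{Plan of the paper}
Section~\ref{sec:notation} constructs the limiting representation, and
Section~\ref{sec:local} contains the local harmonic analysis. In
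Sections~\ref{sec:rec}--\ref{sec:few} we check the three hypotheses of the
following theorem, in which $A$ is the geodesic flow and $M$ is its centralizer
in $K$.

\begin{thm}[{\cite[Thm.~1.5]{EL}; see also \cite[\S1.4]{STS4}}]\label{thm:EL}
Let $\Lambda<G\times G_S$ be discrete, and let $\mu$ be an $AM$-invariant
probability measure on $\Lambda\bs(G\times G_S)$. Assume the following.
\begin{enumerate}[(I)]
\item For every Borel set $B$ and almost every $z\in B$, the set
$\{s\in G_S: zs\in B\}$ is unbounded.
\item Almost all $A$-ergodic components of $\mu$ have positive entropy.
\item Almost every point has finite stabilizer in $M\times G_S$.
\end{enumerate}
Then $\mu$ is an average of homogeneous measures, each invariant under $A$ and
under a non-compact connected semisimple subgroup of $G$.
\end{thm}

Theorems~\ref{thm:one} and~\ref{thm:two} are deduced in
Section~\ref{sec:proof}, and Theorem~\ref{thm:sharp} is proved in
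Section~\ref{sec:sharp}.

\section{Conventions and notation}\label{sec:notation}

\subsection{The spaces}
Fix independent isotropic vectors $e_\pm\in V_\R$ whose span contains the point
of $\HH^4$ fixed by $K$. The element $a_t\in A$ multiplies $e_\pm$ by
$e^{\pm t}$ and fixes their orthogonal complement. The group $M$ acts on
$\langle e_+,e_-\rangle$ by $\pm1$, and $T^1Y=X/M$. The endpoints of the geodesic
through $g\in G$ are $g^\pm=\R ge_\pm\in\partial\HH^4$.

Shrinking $\Kf$ outside $S$, we may assume that $Y$ is a manifold. The space $X$
is a finite union of pieces $\tX/K_S$, where
$$\tX=\Lambda\bs(G\times G_S)$$
and $\Lambda<\GG(F)$ is an $S$-congruence subgroup. These pieces are preserved
by $\Delta$ and by $\calH_S$, so we treat one at a time and write $X=\tX/K_S$.
For this reason, in Sections~\ref{sec:notation}--\ref{sec:proof} quasimodes are
only required to have norm at most $1$. We identify measures on $T^1Y$ with
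$M\times K_S$-invariant measures on $\tX$.

\subsection{Spherical analysis}
Give each $V_\pp$ the norm defined by a $K_\pp$-invariant lattice, and for
$s\in G_S$ let $\norm s=\prod_\pp\norm{s_\pp}$ be the product of the operator
norms. Then $\norm s=\norm{s^{-1}}\geq1$. We normalize $\vol(K_S)=1$. By
\cite{Mac}, every $\tau\in\calH_S$ satisfies
$\tau(s)=\int\hat\tau(\theta)\,\omega_\theta(s^{-1})\,d\Pl(\theta)$, and the
tempered spherical functions $\omega_\theta$ are bounded by the Harish-Chandra
function $\Xi$. The half sum of the positive roots is $(3/2,1/2)$, so
\begin{equation}\label{eq:Xi}
\Xi(s)\ll_\epsilon\prod_{\pp\in S}
\norm{s_\pp}^{-1+\epsilon}\norm{\wedge^2s_\pp}^{-1/2}
\ll\norm s^{-3/2+\epsilon}.
\end{equation}
For measures on $\Theta_S$, the words \emph{singular} and \emph{absolutely
continuous} always refer to $\Pl$.

\begin{lem}\label{lem:criterion}
Let $\varrho$ be a finite measure on $\Theta_S$. Suppose that
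$\int\hat\tau\,d\varrho=\int\tau\,dm$ for all $\tau\in\calH_S$, where $m$ is a
complex Radon measure on $G_S$ with $\int\Xi\,d\abs m<\infty$. Then $\varrho$
is absolutely continuous.
\end{lem}
\begin{proof}
By Fubini's theorem $\int\hat\tau\,d\varrho=\int\hat\tau b\,d\Pl$, where
$b(\theta)=\int\omega_\theta(s^{-1})\,dm(s)$ is bounded. The functions
$\hat\tau$ are dense in $C(\Theta_S)$.
\end{proof}

\subsection{Systems}\label{sec:systems}
Let $Z$ be a second countable locally compact right $G_S$-space. A
\emph{system} over $Z$ consists of a unitary representation $\pi$ of $G_S$ on a
separable Hilbert space $\calV$ and a non-degenerate $*$-representation $E$ of
$C_0(Z)$ on $\calV$ such that
$\pi(s)E(\varphi)\pi(s)^{-1}=E(\varphi(\,\cdot\,s))$. We extend $E$ to bounded
Borel functions and to Borel sets. A vector $f\in\calV$ defines the measure
$\mu_f(B)=\norm{E(B)f}^2$ on $Z$. If $f$ is $K_S$-fixed, it also has a Hecke
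spectral measure $\varrho_f$. When $B$ is invariant, $E(B)$ commutes with $\pi$,
and so $\varrho_{E(B)f}\le\varrho_f$. We use two standard constructions.

\emph{Imprimitivity.} If an invariant Borel set $B$ admits an equivariant Borel
map to $H\bs G_S$, then the representation on $E(B)\calV$ is induced from $H$
\cite{Mackey}. Moreover, a system over $Z\times(H\bs G_S)$ is induced from a
system $(\sigma,E_0)$ over $Z$ for the group $H$ \cite{Green}. In this case, for
a $G_S$-invariant Borel set $B\subset Z$, the projection $E(B\times H\bs G_S)$
acts on $\Ind_H^{G_S}\sigma$ by applying $E_0(B)$ pointwise.

\emph{Extension.} Let $Z'\to Z$ be an equivariant map, and let $(m_z)$ be an
equivariant Borel family of $\sigma$-finite measures on its fibres. If
$\calV=\int^\oplus\calV_z$ is a system over $Z$, then
$\int^\oplus\calV_z\otimes L^2(m_z)$ is a system over $Z'$.

\begin{lem}\label{lem:limit}
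\begin{enumerate}[(a)]
\item Let $f_j$ be a bounded sequence of $K_S$-fixed vectors in systems over
$Z$, with $\mu_{f_j}\to\mu$ and $\varrho_{f_j}\to\varrho$ in the weak-$*$
topology. Then some system over $Z$ has a $K_S$-fixed vector $f$ with
$\mu_f=\mu$ and $\varrho_f\le\varrho$.
\item The same conclusion holds with $Z=\tX$ if $\mu$ is the quantum limit of
quasimodes $\phi_j$ with $\varrho_{\phi_j}\to\varrho$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) An ultraproduct of the Hilbert spaces carries covariant actions of $C_0(Z)$
and of the abstract group $G_S$. Let $f'$ be the class of $(f_j)$, and let
$\calV$ be the closed span of the vectors $E(\varphi)\pi(s)f'$. This space is
separable and invariant under both actions, and $E$ is non-degenerate on it.
Since each $\pi(s)f'$ has open stabilizer, $\pi$ is continuous on $\calV$. Let
$f$ be the projection of $f'$ to $\calV$. The projection commutes with both
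actions and $E(\varphi)f=E(\varphi)f'$, which gives the claim.

(b) For open compact $K'<G_S$ put $Y_{K'}=\tX/(K\times K')$. Use the completed
union, over $K'$, of the ultrapowers of $L^2(Y_{K'})$. A symbol
$b\in C_{\mathrm c}^\infty(T^*Y_{K'})$ acts at every smaller level through its
semiclassical quantization $\Op_{1/r_j}(b)$. Up to errors of norm $o(1)$,
quantization is independent of choices, is compatible with finite coverings and
isometries, preserves products and adjoints, and has norm at most $\sup\abs b$
\cite[Chs.~4, 5, 14]{Zw}. So the argument of (a) gives a system over
$\varprojlim T^*Y_{K'}$. By \eqref{eq:quasimode}, the measure $\mu_f$ is carried
by the unit covectors, which form the space $\tX/M$. Restrict to this invariant
set, extend to $\tX$ using the Haar probability measures on the $M$-orbits, and
take the vector $f\otimes1$.
\end{proof}

\section{Non-concentration and absolutely continuous spectrum}\label{sec:local}

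\subsection{Strongly tempered subgroups}
\begin{defn}
A unitary representation of $G_S$ is \emph{absolutely continuous} if
$\varrho_f\ll\Pl$ for each of its $K_S$-fixed vectors $f$. A closed unimodular
subgroup $H<G_S$ is \emph{strongly tempered} if $\int_H\Xi<\infty$.
\end{defn}

Absolute continuity is preserved by subrepresentations, by direct integrals,
and by tensor products over disjoint sets of primes. The next lemma is the
spherical case of the principle in \cite[\S6.2]{SaV}.

\begin{lem}\label{lem:ST}
If $H$ is strongly tempered, then $\Ind_H^{G_S}\sigma$ is absolutely continuous
for every unitary representation $\sigma$ of $H$.
\end{lem}
\begin{proof}
The $K_S$-fixed vectors with absolutely continuous spectral measure form a
closed subspace. So it suffices to consider a vector $f$ supported on one double
coset $HsK_S$. For such a vector, with $v=f(s)$ and a constant $c>0$,
$$\langle\pi(\tau)f,f\rangle
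=c\int_H\tau(s^{-1}hs)\langle\sigma(h)v,v\rangle\,dh .$$
Since $\Xi(s^{-1}hs)\ll_s\Xi(h)$, Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{cor}\label{cor:null}
Let $f$ be a $K_S$-fixed vector in a system over $Z$, with $\varrho_f$ singular.
Suppose that an invariant Borel set $B\subset Z$ admits an equivariant Borel map
to a countable union of homogeneous spaces with strongly tempered stabilizers.
Then $\mu_f(B)=0$.
\end{cor}
\begin{proof}
By imprimitivity and Lemma~\ref{lem:ST}, the measure $\varrho_{E(B)f}$ is
absolutely continuous. It is also bounded by $\varrho_f$, so it vanishes.
\end{proof}

Now fix $\pp\in S$ and write $k=F_\pp$. Let $(\,,\,)$ be the bilinear form with
$(v,v)=2Q(v)$. For a totally isotropic line or plane $U\subset V_\pp$, let $N_U$
be the unipotent radical of its stabilizer. We call these subgroups
\emph{horospherical}.

Choose isotropic vectors $x,x^*$ with $(x,x^*)=1$, and let $V'$ be their
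orthogonal complement. The stabilizer of $kx$ is $L\ltimes N$, where
$L=k^\times\times\SO(V')$ and $N=N_{kx}=\{n(w):w\in V'\}$. Explicitly,
\begin{equation}\label{eq:n}
n(w)x^*=x^*+w-Q(w)x,\qquad n(w)v=v-(v,w)x\quad(v\in V').
\end{equation}
Fix a non-trivial character $\psi$ of $k$. For $0\ne\xi\in V'$ put
$\psi_\xi(n(w))=\psi((w,\xi))$. Let $L_\xi$ be the stabilizer of $\psi_\xi$ in
$L$, and let $N^\xi=\{n(w):w\perp\xi\}$. If $\xi$ is anisotropic, then $L_\xi$
contains the torus $\SO(\xi^\perp\cap V')$ with index $2$. If $\xi$ is
isotropic, then $L_\xi$ is isomorphic to the Borel subgroup of $\SO(V')$
stabilizing $k\xi$. This is the affine group $k^\times\ltimes N'$, where
$N'\simeq k$.

\begin{lem}\label{lem:list}
The following subgroups of $G_\pp$ are strongly tempered:
\begin{enumerate}[(i)]
\item the stabilizer of a non-degenerate plane;
\item $L_\xi N^\xi$, for anisotropic $\xi$;
\item $N^\xi$, for isotropic $\xi$.
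\end{enumerate}
\end{lem}
\begin{proof}
All three are unimodular. In cases (i) and (ii) we claim that the elements of
norm at most $T$ have volume $O(T\log^2T)$, which suffices by \eqref{eq:Xi}. In
(i) the group is, up to finite index, the product of a form of $\SO(2)$ and a
form of $\SO(3)$. These contribute $O(\log T)$ and $O(T)$. In (ii), formula
\eqref{eq:n} shows that $\norm{n(w)l}\le T$ forces
$\norm l,\norm w,\abs{Q(w)}\ll T$. The set of such $l$ has volume $O(\log T)$.
The set of such $w$ in a non-degenerate plane has volume $O(T\log T)$.

For (iii), note that the component of $n(w)(x^*\wedge v)$ in $x\wedge V'$ is
$x\wedge((v,w)w-Q(w)v)$. It is homogeneous of degree $2$ in $w$, and for each
$w\ne0$ it is non-zero for some $v$. Hence $\norm{\wedge^2n(w)}\gg\norm w^2$.
Choose coordinates $w=(a,b)$ on $\xi^\perp\cap V'$ in which $Q(w)$ is a non-zero
multiple of $b^2$. Then \eqref{eq:Xi} gives
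$$\Xi(n(w))\ll\max(1,\abs a,\abs b^2)^{-1+\epsilon}\max(1,\abs a)^{-1}
\le\max(1,\abs a)^{-5/4+\epsilon}\max(1,\abs b)^{-3/2},$$
which is integrable.
\end{proof}

\subsection{Stabilizers of flags}
\begin{prop}\label{prop:local}
Let $H=\prod_{\pp\in S}H_\pp$. Suppose that each $H_\pp$ is the stabilizer
either of a non-degenerate plane, or of a pair $\ell\subset\Pi$ in which $\ell$
is an isotropic line and $\Pi\subset\ell^\perp$ is a plane. Let $\sigma$ be a
unitary representation of $H$ in which no horospherical subgroup contained in
$H$ fixes a non-zero vector. Then $\pi=\Ind_H^{G_S}\sigma$ is absolutely
continuous.
\end{prop}
\begin{proof}
The groups $H_\pp$ are of type I \cite{BE}. So $\sigma$ is a direct integral of
tensor products of irreducible representations, almost all of which satisfy the
hypothesis. We may therefore assume that $S=\{\pp\}$ and that $\sigma$ is
irreducible. By Lemmas~\ref{lem:ST} and~\ref{lem:list}(i), we may also assume
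that $H$ is the stabilizer of $\ell=kx$ and $\Pi=kx+y$, for a line
$y\subset V'$.

Then $H=(H\cap L)\ltimes N$, and $N$ has no fixed vectors. By Mackey's theory of
semidirect products, $\sigma$ is induced from a representation
$\chi\otimes\psi_\xi$ of $DN$, where $\xi\ne0$ and $D=H\cap L_\xi$. Inducing in
stages, we get
$$\pi=\Ind_{L_\xi N}^{G_\pp}(\chi'\otimes\psi_\xi),\qquad
\chi'=\Ind_D^{L_\xi}\chi .$$

Suppose that $\xi$ is anisotropic. Since $L_\xi N/N^\xi\simeq L_\xi\times k$,
$$\Ind_{L_\xi N^\xi}^{G_\pp}\chi'
=\int_k^\oplus\Ind_{L_\xi N}^{G_\pp}(\chi'\otimes\psi_{c\xi})\,dc .$$
Conjugation by the centre of $L$ identifies every term with $c\neq0$ with $\pi$.
Thus the left side is a multiple of $\pi$, and it is absolutely continuous by
Lemmas~\ref{lem:ST} and~\ref{lem:list}(ii).

Suppose that $\xi$ is isotropic. We claim that $\chi'$ has no $N'$-fixed
vectors. If $y\ne k\xi$ then $D\cap N'=1$, because a non-trivial element of $N'$
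preserves only one line of $V'$. Hence $\chi'|_{N'}$ is a multiple of the regular
representation. If $y=k\xi$ then $\chi'=\chi$, and an $N'$-fixed vector of
$\chi\otimes\psi_\xi$ is fixed by $N'N^\xi=N_\Pi$. As $N_\Pi$ is normal in $H$,
it would then fix a non-zero vector of $\sigma$, contrary to the hypothesis.
This proves the claim.

By the representation theory of the affine group, $\chi'$ is now a multiple of
$\Ind_{N'}^{L_\xi}\psi$. So $\pi$ is a multiple of the representation induced
from a generic character of the maximal unipotent subgroup $N'N$. The generic
characters form one conull orbit of the maximal torus in the dual of
$N'N/N^\xi\simeq k^2$. Hence $L^2(N^\xi\bs G_\pp)$ is a multiple of the same
representation (compare \cite[\S6.3]{SaV}), and Lemmas~\ref{lem:ST}
and~\ref{lem:list}(iii) finish the proof.
\end{proof}

\section{Recurrence}\label{sec:rec}
Throughout Sections~\ref{sec:rec}--\ref{sec:few}, let $\phi_j$ be quasimodes
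with quantum limit $\mu$ such that $\varrho_{\phi_j}$ converges to a
\emph{singular} measure $\varrho$. Let $f$ be the vector given by
Lemma~\ref{lem:limit}(b). Thus $\mu_f=\mu$ and $\varrho_f$ is singular.

\begin{prop}\label{prop:rec}
The measure $\mu$ satisfies condition \textup{(I)}.
\end{prop}
\begin{proof}
Otherwise there is a compact set $B\subset\tX$ of positive measure such that
$\{s:zs\in B\}$ is bounded for every $z\in B$. For $z\in BG_S$, the set
$\{sK_S:zs\in B\}$ is then a finite non-empty subset of $G_S/K_S$. It depends on
$z$ in a Borel and equivariant way. There are countably many such subsets, and
their stabilizers are compact. Corollary~\ref{cor:null} gives $\mu(BG_S)=0$, a
contradiction.
\end{proof}

\section{Positive entropy}\label{sec:entropy}
Call a compact set $\Omega\subset G$ \emph{thin} if the set of endpoints
$\{g^\pm:g\in\Omega\}$ has upper box dimension zero. Put
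$Z_\Omega=\Lambda\bs(\Lambda\Omega\times G_S)$. This is a $G_S$-invariant Borel
subset of $\tX$ of Haar measure zero.

\begin{lem}\label{lem:thin}
If condition \textup{(II)} fails, then $\mu(Z_\Omega)>0$ for some thin set
$\Omega$.
\end{lem}
\begin{proof}
Project the components of zero entropy to $X$. On some $G$-orbit
$\Gamma\bs G\subset X$ we obtain a non-zero invariant measure $\mu_0\le\mu$ of
zero entropy. Choose a bounded Borel set $B\subset G$ that injects into
$\Gamma\bs G$ and has positive measure. The first return map of $a_1$ to $B$ has
the form $g\mapsto\gamma(g)^{-1}ga_{n(g)}$ with $\gamma(g)\in\Gamma$. The return
time $n$ is integrable, and for given $n$ there are $e^{O(n)}$ possible values
of $\gamma$. So the partition of $B$ by $(n,\gamma)$ has finite entropy.

The return map has zero entropy, by Abramov's formula. By the theorems of
Shannon--McMillan--Breiman and Egorov, some compact set $\Omega\subset B$ of
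positive measure therefore realizes only $e^{o(R)}$ forward and $e^{o(R)}$
backward itineraries of length $R$. If $g$ and $h$ have the same forward
itinerary, then $ga_t$ and $ha_t$ lie in one translate of $B$ for some $t\ge R$.
Hence $g^+$ and $h^+$ are at distance $O(e^{-R})$. The same holds backwards, so
$\Omega$ is thin.
\end{proof}

\subsection{Horospherical measures}
The first half of the next proof is the usual mixing argument for horospherical
flows; compare \cite{Dani}.

\begin{lem}\label{lem:horo}
Let $\nu$ be a finite measure on $\tX$ that is invariant under a horospherical
subgroup $N_U<G_\pp$. Then $\nu(Z_\Omega)=0$ for every thin set $\Omega$.
\end{lem}
\begin{proof}
Let $\mathcal D$ be the set of points $\Lambda(g,s)$ for which $s_\pp U$ contains
a non-zero vector of $V$. This set is $N_U$-invariant, so we may treat it and its
complement separately.

Suppose that $\nu(\mathcal D)=0$. Let $\varpi$ be a uniformizer. In a split
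torus adapted to $K_\pp$, choose an element $a$ acting by $\varpi^{-1}$ on $U$,
by $\varpi$ on a dual isotropic subspace, and trivially on the orthogonal
complement of the two. We claim that for $z=\Lambda(g,s)\notin\mathcal D$, the
sequence $za^j$ returns infinitely often to some compact set. If not, then
$F=\Q$, and by Mahler's criterion the least adelic norm, measured at $za^j$, of a
non-zero vector of $V$ tends to $0$. By the product formula, the vectors of
sufficiently small norm are isotropic and mutually orthogonal, so they span a
single line. Since $a$ changes norms by a bounded factor, this line $\Q\xi$ is
eventually independent of $j$. Then $a^{-j}s_\pp^{-1}\xi\to0$, so
$\xi\in s_\pp U$. This contradiction proves the claim.

Let $0\le\varphi\in C_{\mathrm c}(X)$ and put
$T_j\varphi(z)=\int_{K_\pp}\varphi(zka^{-j})\,dk$. By strong approximation, a
function on $\tX$ that is invariant under the image of $\mathrm{Spin}(V_\pp)$ is
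invariant under the identity component $G^0$. Hence, by the Howe--Moore theorem,
$T_j\varphi$ is the sum of a locally constant function of size
$O(\int\varphi\,dx)$ and a function tending weakly to zero. Since $T_j$ commutes
with $G$, these functions are equicontinuous, and the convergence is locally
uniform.

Let $N_j=a^j(N_U\cap K_\pp)a^{-j}$. These compact groups increase to $N_U$. The
set $N_0a^{-j}K_\pp$ fills a proportion of $K_\pp a^{-j}K_\pp$ that is bounded
below. So the average of $\varphi$ over $zN_j=za^jN_0a^{-j}$ is
$O(T_j\varphi(za^j))$. These averages converge $\nu$-almost everywhere, by the
martingale theorem, and by the claim their limit is $O(\int\varphi\,dx)$.
Integrating, we find that the projection of $\nu$ to $X$ is absolutely continuous
with respect to Haar measure. Hence $\nu(Z_\Omega)=0$.

Suppose now that $\nu$ is carried by $\mathcal D$, so that $F=\Q$. Let $C$ be the
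centre of $N_U$. It is contained in $N_\ell$ for every line $\ell\subset U$. Let
$z=\Lambda(g,s)$ and $0\neq\xi\in V\cap s_\pp U$, and let $\mathbb N$ be the
unipotent radical of the stabilizer of $\Q\xi$, a vector group over $\Q$. Then
$C'=s_\pp Cs_\pp^{-1}$ is a non-zero subspace of $\mathbb N(\Q_\pp)$. The orbit
$zC$ is the image of $C'$ under the map $n\mapsto\Lambda n(g,s)$ from the compact
abelian group $(\Lambda\cap\mathbb N(\Q))\bs\mathbb N(\R\times\Q_S)$ to $\tX$. So
$zC$ equidistributes to the image $m_z$ of the Haar measure on the closure of
$C'$, and $\nu=\int m_z\,d\nu(z)$.

The characters of this compact group come from rational linear forms on
$\mathbb N$, and those that are trivial on $C'$ span a proper subspace. Hence the
closure of $C'$ contains the image of a line $\{n_t\}\subset\mathbb N(\R)$. For
every $h\in G$, at least one of the points $n_th^\pm$ moves along a straight line
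in $\partial\HH^4\setminus\{\R\xi\}\simeq\R^3$. The endpoints of $\Lambda\Omega$
have Hausdorff dimension zero, so $n_th\notin\Lambda\Omega$ for almost every
$t$. Thus $m_z(Z_\Omega)=0$ for every $z\in\mathcal D$.
\end{proof}

\subsection{Returns to a tube}
By a \emph{flag} we mean a pair $\ell\subset\Pi$ consisting of a line and a
plane. Write $\calF(F)$ for the set of flags in $V$. It embeds diagonally in the
compact space $\calF_S=\prod_{\pp\in S}\calF(F_\pp)$.

\begin{lem}\label{lem:dio}
For each compact set $\Omega\subset G$ there is a constant $C$ such that the
following holds for all large $R$. Let $\Omega'\subset\Omega$ be a set on which
$g^+$ and $g^-$ vary by at most $\delta=e^{-CR}$, and put
$$\calE=\{\gamma\in\Lambda:\gamma\Omega'\cap\Omega'\neq\emptyset,\
\log\norm\gamma\le6R\}.$$
Then there is a flag $\mathfrak f\in\calF(F)$ with
$\#\{\gamma\mathfrak f:\gamma\in\calE\}\le R^C$.
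\end{lem}
\begin{proof}
In a fixed basis of $V$, the entries of the elements of $\calE$ are bounded at
the places outside $S$, are integral at almost all of them, and have size
$e^{O(R)}$ at the places of $S$. Fix $g\in\Omega'$. Up to an error $O(\delta)$,
each $\gamma\in\calE$ maps $ge_\pm$ to a bounded multiple of itself.

The $F$-algebra $\mathcal A$ generated by $\calE$ is spanned by the words $c$ of
length at most $25$. Let $W\subset V$ be the common kernel of the matrices
$(\gamma\gamma'-\gamma'\gamma)c$, for $\gamma,\gamma'\in\calE$. These matrices are
bounded, and they are $O(\delta)$ on the plane $g\langle e_+,e_-\rangle$. So every
$4\times4$ minor formed from any four of their rows is $O(\delta)$. If $C$ is
large, the product formula forces all these minors to vanish. Hence
$\dim W\ge2$. By construction $\mathcal A$ preserves $W$ and acts on it
commutatively.

Let $0\subset W_1\subset W_2\subset\cdots$ be a composition series of $W$. If
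$\dim W_1\ge2$, take any flag $\mathfrak f$ in $W_1$ and put $W'=W_1$. Otherwise
take $\mathfrak f=(W_1\subset\Pi)$ with $\Pi\subset W_2$, and put $W'=W_2/W_1$.
The algebra $\mathcal A$ acts on $W'$ through a homomorphism $\chi$ onto a field
of degree at most $5$ over $F$. In both cases $\chi(\gamma)$ determines
$\gamma\mathfrak f$.

Now $\chi(\gamma)$ is an eigenvalue of $\gamma$. It is therefore a unit away from
$S$, its valuations above $S$ are $O(R)$, and its archimedean absolute values are
bounded above and below. So it generates one of $O(R^{5\abs S})$ fractional
ideals. Two values that generate the same ideal differ by a unit of bounded
degree with bounded conjugates, and there are boundedly many such units.
\end{proof}

\subsection{Proof of condition (II)}
By Lemma~\ref{lem:thin} it remains to prove the following.

\begin{prop}\label{prop:entropy}
If $\Omega$ is thin then $\mu(Z_\Omega)=0$.
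\end{prop}
\begin{proof}
For a large integer $R$, partition $\Omega$ into $e^{o(R)}$ Borel sets $\Omega_i$
as in Lemma~\ref{lem:dio}, and let $\mathfrak f_i$ be the associated flags. For
$(g,s)\in G\times G_S$ put
$$\calS_r(g,s)=\bigcup_i\{\gamma\mathfrak f_i:\gamma\in\Lambda,\
g\in\gamma\Omega_i,\ \log\norm{s^{-1}\gamma}\le r\}\subset\calF(F).$$
These sets are $\Lambda$-equivariant and right $K_S$-invariant. If $r\le 3R$ and
$\gamma,\gamma'$ occur with the same index $i$, then $\gamma^{-1}\gamma'$ lies in
the set $\calE$ attached to $\Omega_i$. Hence $\#\calS_{3R}(g,s)\le e^{o(R)}$.
Let $w_R(g,s)$ be the average, over the integers $R<r\le2R$, of the uniform
probability measures on $\calS_r(g,s)$, where an empty set contributes $0$.

Fix $g\in\Lambda\Omega$, $s,s_0\in G_S$, and an integer $c\ge\log\norm{s_0}$.
The set $\calS_r(g,s)$ is non-empty once $r$ exceeds a bound independent of $R$,
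and
$$\calS_{r-c}(g,s)\subset\calS_r(g,ss_0)\subset\calS_{r+c}(g,s).$$
So for large $R$ the measure $w_R(g,s)$ has mass $1$, and
\begin{equation}\label{eq:folner}
\norm{w_R(g,ss_0)-w_R(g,s)}_1
\le\frac2R\sum_{R<r\le2R}\log\frac{\#\calS_{r+c}(g,s)}{\#\calS_{r-c}(g,s)}
\le\frac{4c}R\log\#\calS_{3R}(g,s)\longrightarrow0 .
\end{equation}

Let $G_S$ act on $\tX\times\calF_S$ by
$(z,\mathfrak f)s_0=(zs_0,s_0^{-1}\mathfrak f)$. Extend the system containing $f$
to this space as in \S\ref{sec:systems}, using the counting measure on
$s^{-1}\calF(F)$ over $z=\Lambda(g,s)$. Define a $K_S$-fixed vector by
$$f_R(z,s^{-1}\mathfrak f)=w_R(g,s)(\mathfrak f)^{1/2}f(z).$$
Then $\langle\pi(s_0)f_R,f_R\rangle=\langle E(\kappa_R)\pi(s_0)f,f\rangle$, where
$\kappa_R=\langle w_R(g,ss_0)^{1/2},w_R(g,s)^{1/2}\rangle$. By
\eqref{eq:folner}, the functions $\kappa_R$ tend pointwise to the indicator
function of $Z_\Omega$. Hence $\varrho_{f_R}\to\varrho_{E(Z_\Omega)f}$, which is
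singular. Likewise the projection of $\mu_{f_R}$ to $\tX$ tends to
$\mu|_{Z_\Omega}$. Since $\calF_S$ is compact, Lemma~\ref{lem:limit}(a) gives a
system over $\tX\times\calF_S$ with a vector $f_\infty$ such that
$\varrho_{f_\infty}$ is singular and $\mu_{f_\infty}$ projects onto
$\mu|_{Z_\Omega}$. We restrict this system to $Z_\Omega\times\calF_S$.

At each prime, send a flag $\ell\subset\Pi$ to $\Pi$ if $\Pi$ is non-degenerate,
to the pair $\operatorname{rad}\Pi\subset\Pi$ if the radical is a line, and to
itself if $\Pi$ is totally isotropic. This is an equivariant Borel map onto
finitely many orbits, whose stabilizers $H$ are as in
Proposition~\ref{prop:local}. Over each orbit the representation is
$\Ind_H^{G_S}\sigma$, where $\sigma$ is part of a system over $\tX$ that is
carried by $Z_\Omega$. If a vector $v$ of $\sigma$ is fixed by a horospherical
subgroup, then so is the measure $\mu_v$, and Lemma~\ref{lem:horo} gives $v=0$.
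By Proposition~\ref{prop:local}, $\varrho_{f_\infty}$ is therefore absolutely
continuous. Hence $f_\infty=0$ and $\mu(Z_\Omega)=0$.
\end{proof}

\section{Few exceptional returns}\label{sec:few}
For $g\in G$ let $W(g)$ be the smallest $F$-subspace of $V$ whose real span
contains $ge_+$ and $ge_-$. It is non-degenerate, since its real span contains a
negative vector. We will prove the following.

\begin{prop}\label{prop:hull}
For $\mu$-almost every point $\Lambda(g,s)$ we have $W(g)=V$.
\end{prop}

This implies condition (III). Indeed, an element of $M\times G_S$ that fixes
$\Lambda(g,s)$ has the form $(g^{-1}\gamma g,s^{-1}\gamma s)$ with
$\gamma\in\Lambda$. Then $W(g)$ lies in the kernel of $\gamma-1$ or of
$\gamma+1$. If $W(g)=V$, it follows that $\gamma=1$, because $\dim V$ is odd.

\subsection{Geodesics and surfaces}
On the set where $\dim W(g)$ is $2$ or $3$, send $\Lambda(g,s)$ to
$s^{-1}W(g)$ or to $s^{-1}W(g)^\perp$ respectively. This is an equivariant choice
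of a non-degenerate plane at each $\pp\in S$. By Lemma~\ref{lem:list}(i) and
Corollary~\ref{cor:null}, the set is $\mu$-null.

For an $F$-subspace $W$, let $\HH_W\subset\HH^4$ be the totally geodesic
submanifold cut out by $W_\R$. Fix $s\in G_S$, and pull $\phi_j$ and $\bar\mu$
back to the sheet $\HH^4\times\{sK_S\}$, which covers a component of $Y$. A
geodesic that is not contained in $\HH_W$ meets it at most once. Since $\mu$ is
invariant under the flow, we conclude that
\begin{equation}\label{eq:small}
\bar\mu(\HH_W)=0\qquad\text{if }\dim W\le3 .
\end{equation}

\subsection{Hypersurfaces}
Let $W$ have signature $(3,1)$. There are countably many choices of $W$ and of
the sheet, so Proposition~\ref{prop:hull} will follow once we show that
$\bar\mu(\HH_W)=0$. We use Fermi coordinates $(y,t)\in\HH_W\times\R$, in which
$$\Delta=\partial_t^2+3\tanh t\,\partial_t+\cosh^{-2}t\,\Delta_y,\qquad
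d\vol=\cosh^3t\,dy\,dt .$$

\begin{lem}\label{lem:period}
For $\chi\in C_{\mathrm c}^\infty(\HH_W)$, the functions
$P_j(t)=\int\chi(y)\phi_j(y,t)\,dy$ are bounded on $[-1,1]$, uniformly in $j$.
\end{lem}
\begin{proof}
Put $p=P_j\cosh^{3/2}t$. Moving $\Delta_y$ onto $\chi$ and using
\eqref{eq:quasimode}, we get $\norm{p''+r_j^2p}=O(r_j)$ and $\norm p=O(1)$ in
$L^2[-1,1]$. By variation of constants,
$p=c_+e^{ir_jt}+c_-e^{-ir_jt}+O(1)$ pointwise. The bound on $\norm p$ then gives
$c_\pm=O(1)$.
\end{proof}

The discriminant of $W$ is negative at the given real place. So
$\mathbb D=\mathrm{Spin}(W)$ is the norm-one group of a quaternion algebra over a
quadratic \emph{field} extension of $F$. Put $D_S=\prod_{\pp\in S}\mathbb
D(F_\pp)$, and let $\Lambda'<\mathbb D(F)$ be the preimage of $\Lambda$. This is
an $S$-congruence subgroup, and its image has finite index in the stabilizer
$\Lambda_W$ of $W$ in $\Lambda$. For $h\in D_S$, let $\norm h$ be the norm of its
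image in $G_S$. The Cartan decomposition shows that the Harish-Chandra function
of $D_S$ is $\Xi_D(h)\ll\norm h^{-1+\epsilon}$, and that
\begin{equation}\label{eq:volume}
\vol\{h\in D_S:\norm h\le T\}\ll T^{2+\epsilon}.
\end{equation}

By \cite{BB}, every local component of a cuspidal representation of
$\mathrm{GL}_2$ over a number field is within $\vartheta=7/64$ of being tempered.
The Jacquet--Langlands correspondence transfers this bound to the complement of
the constants in $L^2(\Lambda'\bs\mathbb D(\R)\times D_S)$. So, for a given open
compact $K'<D_S$, matrix coefficients of $K'$-fixed unit vectors in this
complement are $O(\Xi_D^{1-2\vartheta-\epsilon})$; see \cite[\S9.1]{Ven}. In
particular they are $O(\norm h^{-3/4})$. Apply this to the Poincar\'e series of
$u\otimes1_{K'}$ and $u'\otimes1_{K'}$, where $u,u'\in L^2(\HH_W)$ are supported
in a fixed compact set. After unfolding, we obtain
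\begin{equation}\label{eq:gap}
\frac1{\vol(K'hK')}\Bigl|\sum_{\gamma\in\Lambda'\cap K'hK'}
\langle\gamma u',u\rangle\Bigr|
\ll\norm{u'}\Bigl(\Bigl|\int u\,dy\Bigr|+\norm h^{-3/4}\norm u\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:hull}]
Let $0\le\chi\in C_{\mathrm c}^\infty(\HH_W)$ be supported in a ball of $\HH^4$
that injects into $Y$. Put $\chi_\epsilon(y,t)=\chi(y)\chi_0(t/\epsilon)$, where
$\chi_0$ is a bump function on $[-1,1]$ with $\chi_0(0)=1$. Let
$u_j=\chi_{\epsilon_j}\phi_j$, regarded as a function both on $\HH^4$ and on $Y$.
If $\epsilon_j\to0$ slowly enough, then
$$\langle u_j,\phi_j\rangle\to\int_{\HH_W}\chi\,d\bar\mu,\qquad
\langle\gamma u_j,u_j\rangle_{L^2(\HH^4)}\to0
\quad(\gamma\in\Lambda\setminus\Lambda_W).$$
The second limit holds because
$\supp\chi_\epsilon\cap\gamma\supp\chi_\epsilon$ shrinks into
$\HH_{W\cap\gamma W}$, which is null by \eqref{eq:small}. These $\gamma$ are the
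transverse returns of \cite{STS3,STS4}. Passing to a subsequence, assume that
$\varrho_{u_j}\to\varrho'$ and that
$c(\gamma)=\lim\langle\gamma u_j,u_j\rangle$ exists for all $\gamma$. Unfolding
gives
\begin{equation}\label{eq:parallel}
\int\hat\tau\,d\varrho'=\sum_{\gamma\in\Lambda_W}\tau(s^{-1}\gamma s)c(\gamma)
\qquad(\tau\in\calH_S).
\end{equation}

Let $\gamma_1,\dots,\gamma_m$ represent the cosets of the image of $\Lambda'$ in
$\Lambda_W$. Choose $K'$ so small that all the functions
$h\mapsto\tau(s^{-1}h\gamma_is)$ are bi-$K'$-invariant. Up to a constant factor,
\eqref{eq:parallel} then equals
$$\sum_{i=1}^m\int_{D_S}\tau(s^{-1}h\gamma_is)c_i(h)\,dh,\qquad
c_i(h)=\frac1{\vol(K'hK')}\sum_{\gamma\in\Lambda'\cap K'hK'}c(\gamma\gamma_i).$$
The group $\Lambda'$ preserves the coordinate $t$. Apply \eqref{eq:gap} to the
restrictions of $u_j$ and $\gamma_iu_j$ to each level set of $t$, and integrate
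over $\abs t\le\epsilon_j$. By Lemma~\ref{lem:period} and the Cauchy--Schwarz
inequality, the first term contributes $O(\sqrt{\epsilon_j})$. Hence
$c_i(h)\ll\norm h^{-3/4}$. By \eqref{eq:Xi} and \eqref{eq:volume},
$$\int_{D_S}\Xi(s^{-1}h\gamma_is)\abs{c_i(h)}\,dh
\ll\int_{D_S}\norm h^{-9/4+\epsilon}\,dh<\infty .$$
Lemma~\ref{lem:criterion} now shows that $\varrho'$ is absolutely continuous.

Since $\varrho$ is singular, there is a continuous function
$b\colon\Theta_S\to[0,1]$ for which $\int b\,d\varrho'$ and
$\int(1-b)\,d\varrho$ are as small as we please. Letting $b$ act by the
functional calculus, we have
$$\abs{\langle u_j,\phi_j\rangle}
\le\norm{bu_j}\norm{\phi_j}+\norm{u_j}\norm{(1-b)\phi_j}.$$
Thus $\langle u_j,\phi_j\rangle\to0$, that is, $\int_{\HH_W}\chi\,d\bar\mu=0$.
Since $\chi$ was arbitrary, $\bar\mu(\HH_W)=0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:one} and~\ref{thm:two}}\label{sec:proof}

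\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose first that $\varrho$ is singular and $\mu\neq0$. By
Sections~\ref{sec:rec}--\ref{sec:few}, Theorem~\ref{thm:EL} applies to the
normalization of $\mu$. Let $\nu$ be the projection to $X$ of one of the
resulting components.

The connected subgroups of $G$ containing a conjugate of $\SO(2,1)^0$ are the
groups $\SO(U)^0$, with $U\subset V_\R$ indefinite of dimension at least $3$,
together with the groups $\SO(U)^0\times\SO(U^\perp)$ with $\dim U=3$. The measure
$\nu$ is invariant under a conjugate of $\SO(2,1)^0$ and under all its
$A$-conjugates. These generate a group $J=\SO(U)^0$ normalized by $A$, so
$e_\pm\in U$. By Ratner's theorem \cite{Ratner}, each $J$-ergodic component of
$\nu$ is the invariant measure on a closed orbit $\Gamma gJ'\subset X$, where
$J'\supset J$ is connected and $\Gamma<\GG(F)$.

Suppose that $J'\ne G^0$. Then $J'$ preserves a proper subspace $U'\supset U$ and
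contains $\SO(U')^0$. By the Borel density theorem, the group
$\Gamma\cap gJ'g^{-1}$ acts absolutely irreducibly on $gU'$. Since
$\dim U'>5/2$, no other irreducible complex submodule has this dimension. Hence
$gU'$ is defined over $F$, and $W(g)\ne V$ along the whole orbit. By
Proposition~\ref{prop:hull}, such components have total mass zero. So $\mu$ is
$G^0$-invariant, that is, uniform.

Now let $\varrho$ be arbitrary. Both parts of the Lebesgue decomposition of $\mu$
are invariant under the geodesic flow, and by ergodicity the absolutely
continuous part is uniform. So it suffices to show that
$\mu(B)\le\varrho_{\mathrm{ac}}(\Theta_S)$ for every compact Liouville-null set
$B\subset T^1Y$.

Let $C\subset\Theta_S$ be compact with $\Pl(C)=0$. Choose continuous functions
$b_i\colon\Theta_S\to[0,1]$ decreasing to $1_C$, and put
$\phi_j'=b_{i(j)}\phi_j$, where $i(j)\to\infty$ slowly. Hecke operators commute
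with $\Delta$, so the $\phi'_j$ satisfy \eqref{eq:quasimode}. Moreover
$\varrho_{\phi'_j}\to\varrho|_C$ and
$\norm{\phi_j-\phi_j'}^2\to\varrho(\Theta_S\setminus C)$. By the case already
treated, any quantum limit $\mu'$ of the $\phi_j'$ is uniform. For a symbol
$\beta\in C_{\mathrm c}^\infty(T^*Y)$ with $0\le\beta\le1$, the triangle
inequality for $\norm{\Op_{1/r_j}(\beta)\phi_j}$ gives
$$\Bigl(\int\beta^2\,d\mu\Bigr)^{1/2}
\le\Bigl(\int\beta^2\,d\mu'\Bigr)^{1/2}+\varrho(\Theta_S\setminus C)^{1/2}.$$
Letting $\beta$ decrease to $1_B$, we get
$\mu(B)\le\varrho(\Theta_S\setminus C)$. The infimum of the right side over $C$
is $\varrho_{\mathrm{ac}}(\Theta_S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
The $\lambda_j$ are bounded, so we may assume that $\lambda_j\to\lambda$ and
$\varrho_{\phi_j}\to\varrho$. Then
$\int\abs{\hat\tau-\lambda}^2\,d\varrho=0$. By the Satake isomorphism,
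$\hat\tau$ is a non-constant Laurent polynomial, so its level sets are
$\Pl$-null. Hence $\varrho$ is singular, and Theorem~\ref{thm:two} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

\begin{proof}[Proof of \textup{(a)}]
Let $c\subset\HH^4$ be the axis of a hyperbolic element of $\Lambda\cap K_S$. By
commensurability, the image of $c\times\{sK_S\}$ in $Y$ is a closed geodesic $c_s$
for every $s\in G_S$. A generic geodesic has trivial stabilizer in $\Lambda$. So,
given $T$, we may choose a segment of length $T$ on such a geodesic within
distance $1/T$ of $c$. A Gaussian beam along this segment \cite{Ral} is a family
of unit vectors $u_r\in L^2(\HH^4)$, supported in a fixed compact set, with
$$\limsup_{r\to\infty}r^{-1}\norm{(\Delta+r^2)u_r}\ll1/T,$$
whose semiclassical wavefront set consists of forward tangent vectors to the
segment.

For $\kappa\in\calH_S$ with $\norm\kappa_2=1$ put
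$$\phi(z,s)=\sum_{\gamma\in\Lambda}u_r(\gamma z)\kappa(\gamma s).$$
The $\Lambda$-translates of the wavefront set are pairwise disjoint. So, after
unfolding, only the diagonal terms survive as $r\to\infty$. It follows that
$\norm\phi\to1$, that $\limsup r^{-1}\norm{(\Delta+r^2)\phi}\ll1/T$, and that
$\varrho_\phi\to\abs{\hat\kappa}^2\Pl$. The microlocal lifts tend to
$\sum_{s\in G_S/K_S}\abs{\kappa(s)}^2\nu_s$, where $\nu_s$ is a probability
measure within $O(1/T)$ of $c_s$. Now let $T\to\infty$, and let $\hat\kappa$ tend
to $(d\varrho/d\Pl)^{1/2}$ in $L^2(\Pl)$. Then $\kappa$ converges in
$\ell^2(G_S/K_S)$, and a diagonal sequence has the required properties.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Take $V=\Q^{n+1}$ with $Q=-x_0^2+x_1^2+\dots+x_n^2$. Let $Y$ be the space of pairs
$(z,\mathcal L)$ modulo $\SO(V)$, where $z\in\HH^n$ and $\mathcal L$ is in the
genus of $\Z^{n+1}$. The functions below may be pulled back to a manifold cover
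of level prime to $3$. Let $v_1=(1,0,\dots,0)$ and $v_2=(0,1,1,0,\dots,0)$. Their
span $\Pi$ carries the form $-a^2+2b^2$, which is anisotropic over $\Q_3$. In
particular $\Pi$ defines a closed geodesic. Since $n\ge5$, the group
$\SO(V_3)$ has rank at least $3$.

For a self-dual lattice $L\subset V_3$, let $\kappa(L)=1$ if $v_1,v_2\in L$, and
let $\kappa(L)=0$ otherwise. As $\Z_3v_1+\Z_3v_2$ is the unique maximal integral
lattice in $\Pi_3$, the function $\kappa$ is invariant under the stabilizer $H$
of $\Pi_3$ in $\SO(V_3)$. By Witt's theorem for primitive sublattices of a
self-dual $\Z_3$-lattice, the isometry class of $L\cap\Pi_3$ determines the
$H$-orbit of $L$ up to two possibilities. Let $\tau$ be a Hecke operator at $3$
supported on elements of norm at most $3^R$. Then $\tau\kappa$ is supported on
lattices containing $3^Rv_1$ and $3^Rv_2$. For these lattices there are $O(R^2)$
possible isometry classes of $L\cap\Pi_3$, so $\tau\kappa$ lies in a space of
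dimension $O(R^2)$. The operators $\tau$ form a space of dimension $\gg R^3$.
Hence $\tau\kappa=0$ for some $\tau\neq0$, and this $\tau$ is not scalar.

Let $u$ be a coherent state of frequency $1/h$ centred at a unit tangent vector
to the geodesic of $\Pi$, and invariant under the isometries fixing that vector.
For a pair $w=(w_1,w_2)$ with the same Gram matrix as $(v_1,v_2)$, let $u_w$ be
the translate of $u$ by any isometry taking $v_i$ to $w_i$. Put
$$\psi(z,\mathcal L)=\sum_{w\in\mathcal L^2}u_w(z),$$
where the sum is over such pairs. This is a Fourier coefficient of a theta series
of degree $2$. Each term depends on $\mathcal L_3$ through a translate of
$\kappa$, so $\tau\psi=0$. There are finitely many orbits of pairs, and terms with
the same centre are equal. Thus $\psi$ is a finite sum of coherent states on
closed geodesics, and $\norm\psi\asymp1$.

Fix a Schwartz function $\chi$ that is positive on $[0,1]$ and has compactly
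supported Fourier transform. For $T\ge1$ and $m\in\Z$ put
$D_m=T\sqrt{-\Delta}-m$ and $\phi_m=\chi(D_m)\psi$. Then $\tau\phi_m=0$, and by the
spectral theorem
$$\sum_m\norm{\phi_m}^2\gg1,\qquad
\sum_m\bigl(\norm{D_m\phi_m}^2+\norm{D_m^2\phi_m}^2\bigr)\ll1,$$
uniformly in $T$. As $h\to0$, only the terms with $m\sim T/h$ contribute. So one
of these has $\norm{\phi_m}^2\gg h/T$ and
$\norm{D_m\phi_m}+\norm{D_m^2\phi_m}\ll\norm{\phi_m}$. With $r=m/T$, this gives
$\norm{(\Delta+r^2)\phi_m}\ll(r/T)\norm{\phi_m}$. By propagation of singularities
for times $O(T)$, the norm of $\phi_m$ outside any fixed neighbourhood of the
closed geodesics is $O(h^\infty)$. It remains to normalize, and to let $h\to0$
and then $T\to\infty$ along a diagonal sequence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} B.~Bekka and S.~Echterhoff, \emph{On unitary representations of
algebraic groups over local fields}, Represent. Theory \textbf{25} (2021).
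\bibitem{BB} V.~Blomer and F.~Brumley, \emph{On the Ramanujan conjecture over
number fields}, Ann. of Math. \textbf{174} (2011).
\bibitem{BoL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum
limits}, Comm. Math. Phys. \textbf{233} (2003).
\bibitem{BrL} S.~Brooks and E.~Lindenstrauss, \emph{Joint quasimodes, positive
entropy, and quantum unique ergodicity}, Invent. Math. \textbf{198} (2014).
\bibitem{BS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math.
\textbf{106} (1991).
\bibitem{Dani} S.~G.~Dani, \emph{Invariant measures and minimal sets of
horospherical flows}, Invent. Math. \textbf{64} (1981).
\bibitem{dFS1} A.~de Faveri and Z.~Shem-Tov, \emph{Non-escape of mass for
arithmetic quantum limits on hyperbolic $4$-manifolds}, arXiv:2405.04221.
\bibitem{dFS2} A.~de Faveri and Z.~Shem-Tov, \emph{Mass equidistribution for
lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.
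\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{On measures invariant
under diagonalizable actions: the rank-one case and the general low-entropy
method}, J. Mod. Dyn. \textbf{2} (2008).
\bibitem{Green} P.~Green, \emph{The local structure of twisted covariance
algebras}, Acta Math. \textbf{140} (1978).
\bibitem{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum
unique ergodicity}, Ann. of Math. \textbf{163} (2006).
\bibitem{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic
type}, Ramanujan Institute, Madras, 1971.
\bibitem{Mackey} G.~W.~Mackey, \emph{Unitary representations of group
extensions I}, Acta Math. \textbf{99} (1958).
\bibitem{Mar} S.~Marshall, \emph{Upper bounds for Maass forms on semisimple
groups}, arXiv:1405.7033.
\bibitem{Ral} J.~Ralston, \emph{Gaussian beams and the propagation of
singularities}, in Studies in Partial Differential Equations, MAA, 1982.
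\bibitem{Ratner} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of
Math. \textbf{134} (1991).
\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of
arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).
\bibitem{SaV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic
analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).
\bibitem{ST} Z.~Shem-Tov, \emph{Positive entropy using Hecke operators at a
single place}, Int. Math. Res. Not. (2022).
\bibitem{STS3} Z.~Shem-Tov and L.~Silberman, \emph{Arithmetic quantum unique
ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.
\bibitem{STS4} Z.~Shem-Tov and L.~Silberman, \emph{Homogeneity of arithmetic
quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.
\bibitem{SiV} L.~Silberman and A.~Venkatesh, \emph{Entropy bounds and quantum
unique ergodicity for Hecke eigenfunctions on division algebras},
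arXiv:1606.02267.
\bibitem{Sound} K.~Soundararajan, \emph{Quantum unique ergodicity for
$\mathrm{SL}_2(\Z)\bs\HH$}, Ann. of Math. \textbf{172} (2010).
\bibitem{Ven} A.~Venkatesh, \emph{Sparse equidistribution problems, period
bounds and subconvexity}, Ann. of Math. \textbf{172} (2010).
\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math.
\textbf{138}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
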